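\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\C}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\HT}{\overline{\rm HT}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Partial hyperbolicity and spectral decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a $C^1$-generic diffeomorphism of a closed manifold, any chain-recurrence class which is partially hyperbolic with a one-dimensional center is an isolated homoclinic class. In particular, generic diffeomorphisms far from homoclinic tangencies have no aperiodic class, and finiteness of the number of classes holds on an open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center.
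\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral decomposition beyond hyperbolicity}
By Smale's spectral theorem, the recurrent dynamics of a hyperbolic diffeomorphism splits into finitely many transitive pieces. A general diffeomorphism of a closed manifold $M$ still has a decomposition into chain-recurrence classes. But there may be infinitely many classes, and some may be \emph{aperiodic}, that is, contain no periodic orbit. Both phenomena occur for locally $C^1$-generic diffeomorphisms \cite{BD}, in the presence of homoclinic tangencies.

Let $\HT\subset\diff^1(M)$ be the closure of the set of diffeomorphisms with a homoclinic tangency. Crovisier, Sambarino and Yang \cite{CSY} proved that generic diffeomorphisms outside $\HT$ are partially hyperbolic. They asked whether such diffeomorphisms can have aperiodic classes, and pointed to the following stronger statement.

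\begin{conj}[Bonatti \cite{B}]
A generic diffeomorphism in $\diff^1(M)\setminus\HT$ has finitely many chain-recurrence classes.
\end{conj}

We answer their question, and we prove the conjecture when the center is one-dimensional.

\begin{defi}
A compact invariant set \emph{has a one-dimensional center} if it carries a dominated splitting $E^s\oplus E^c\oplus E^u$ where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded and $\dim E^c=1$. The dimensions $s$ of $E^s$ and $u$ of $E^u$ may vanish.
\end{defi}

\begin{mainthm}
For $f$ in a dense $G_\delta$ subset of $\diff^1(M)$, every chain-recurrence class which has a one-dimensional center is a homoclinic class, and is isolated in the chain-recurrent set.
\end{mainthm}

The class may be of saddle type and may contain robust heterodimensional cycles. The closest earlier results are the following.
\begin{itemize}
\item[--] \cite{PS} proves the conjecture on surfaces.
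\item[--] \cite{Y} shows that, generically far from tangencies, aperiodic classes are not Lyapunov stable.
\item[--] \cite{CP} proves that the quasi-attractors are hyperbolic and finitely many, generically far from tangencies and from heterodimensional cycles.
\item[--] \cite{CPS} proves that generic globally partially hyperbolic diffeomorphisms with one-dimensional center have finitely many quasi-attractors. See \cite{CPo} for recent developments.
\end{itemize}
The last three results use that quasi-attractors are saturated by strong unstable leaves, which fails for a general class.

We do not obtain the conjecture in full: classes with two or more non-uniform central bundles are not treated. Corollary~\ref{c.tang} reduces the conjecture to finitely many such classes.

\subsection{Precise statement}
The Main Theorem follows from two perturbation results. The first one deals with sets whose center is neutral.

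\begin{thm}\label{t.neutral}
Let $\Lambda$ be a compact invariant set of $f$ with a one-dimensional center and no periodic point. Assume that all its invariant measures have zero center exponent. Then for any neighborhood $\cU$ of $f$, there is a neighborhood $V_0$ of $\Lambda$ with the following property.

For any compact set $X\subset V_0$ and any neighborhood $V$ of $X$, there is $g\in\cU$, equal to $f$ outside $V$ and arbitrarily $C^0$-close to $f$, such that no diffeomorphism close to $g$ has an ergodic measure supported in $X$ with zero center exponent.
\end{thm}

A periodic orbit is called \emph{contracting} or \emph{expanding} according to the sign of its center exponent. The \emph{shadow} $V(q)$ of an expanding periodic point $q$ is the set of points whose strong stable manifold meets $W^u(q)$; see Section~\ref{ss.def}. Such points are chain-accessible from $q$.

\begin{thm}\label{t.shadow}
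Let $f$ be a diffeomorphism whose periodic orbits are hyperbolic, and let $\C$ be a chain-recurrence class with a one-dimensional center which contains a contracting periodic point $p$. Let $q$ be an expanding periodic point, with orbit near $\C$, such that:
\begin{enumerate}
\item[(i)] $\C$ is contained in the closure of $W^u(q)$;
\item[(ii)] any ergodic measure on $\C$ with positive center exponent gives positive mass to $V(q)$.
\end{enumerate}
Then any neighborhood of $f$ contains a non-empty open set of diffeomorphisms for which every ergodic measure on $H(p)$ with support disjoint from $V(q)$ has a negative center exponent.
\end{thm}

\subsection{Contracting outside the shadow}
Let us describe the difficulty in Theorem~\ref{t.shadow}. The center exponents outside $V(q)$ are non-positive, and we want to lower them. A $C^0$-small perturbation which contracts the center somewhere must expand it nearby. We put the expansion inside $V(q)$, which amounts to widening strips of $W^u(q)$. Enlarging gaps by a $C^1$-perturbation is an idea found in Moreira's work \cite{M} on hyperbolic Cantor sets.

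Here, however, there is no structural stability, and widening one strip may displace the earlier strips from which it comes. We therefore widen strips one at a time, by a rule which never takes back a previous gain (Section~\ref{s.station}). Moreover an orbit may alternate long neutral periods with strong contractions, so the rule has to be run at many scales (Section~\ref{s.cascade}).

\medskip
\paragraph{\bf Organization of the paper.}
Section~\ref{s.pre} collects known results and describes perturbations in towers. Section~\ref{s.main} deduces the Main Theorem from Theorems~\ref{t.neutral} and~\ref{t.shadow}. The first is proved in Section~\ref{s.neutral}, and the second in Sections~\ref{s.station} and~\ref{s.cascade}. The corollaries below are proved in Section~\ref{s.cons}.

\subsection{Consequences}

\begin{cor}\label{c.tang}
A generic diffeomorphism in $\diff^1(M)\setminus\HT$ has no aperiodic class. All its classes are isolated, except perhaps finitely many, each having at least two non-uniform central bundles.
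\end{cor}

Let $\mathcal P\subset\diff^1(M)$ be the open set of diffeomorphisms all of whose classes are hyperbolic or have a one-dimensional center. It contains the globally partially hyperbolic diffeomorphisms with one-dimensional center.

\begin{cor}\label{c.ph}
On an open and dense subset of $\mathcal P$, the number of chain-recurrence classes is finite and locally constant. For generic $f\in\mathcal P$, the chain-recurrent set is a finite union of disjoint homoclinic classes.
\end{cor}

\section{Preliminary definitions and results}\label{s.pre}

\subsection{General definitions}\label{ss.def}
Let $\Lambda$ have a one-dimensional center. We use an adapted metric \cite{G}: for some $\lambda<1$,
$$\|Df_{|E^s}\|\le\lambda\min(1,\|Df_{|E^c}\|),\qquad \|Df^{-1}_{|E^u}\|\le\lambda\min(1,\|Df^{-1}_{|E^c}\|).$$
We fix an open neighborhood $U$ of $\Lambda$ in which the splitting persists for the orbits of diffeomorphisms close to $f$. Continuations of periodic points keep their names.

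For an expanding periodic point $q$, we keep in $W^u(q)$ only the points whose backward orbit stays in $U$. The shadow $V(q)$ consists of the points whose orbit stays in $U$ and which have an iterate whose local strong stable manifold meets $W^u(q)$. It is invariant and, by transversality, open in the maximal invariant set of $U$.

Recall that each class of a diffeomorphism $C^0$-close to $f$ lies in a small neighborhood of a class of $f$.

\subsection{Genericity results}
The following holds for generic $f$.
\begin{itemize}
\item[(G1)] Periodic orbits are hyperbolic and dense in the chain-recurrent set. A class containing a periodic point $p$ equals $H(p)$. Periodic points in the same class remain so for generic nearby diffeomorphisms, and are homoclinically related if they have the same index \cite{BC,ABCDW}.
\item[(G2)] An isolated class has a neighborhood which contains exactly one class for every nearby diffeomorphism \cite[Section 1.2.3]{BC}.
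\item[(G3)] Let $\mu$ be ergodic, with non-zero center exponent, on a class with a one-dimensional center. Then the class contains periodic points with a center exponent of the same sign, and local invariant manifolds of uniform size, which accumulate on a point of the support of $\mu$ \cite[Proposition 1.4]{C1}.
\item[(G4)] If $H(p)$ has a one-dimensional center and is not hyperbolic, and $p$ is contracting, then there are periodic orbits homoclinically related to $p$ with center exponent arbitrarily close to $0$ \cite{BGY}. By shadowing in horseshoes, they can be taken through any open subset of $H(p)$, with a positive center multiplier.
\end{itemize}
We also use Baire's argument: given countably many open sets, a generic diffeomorphism which lies in the closure of one of them belongs to it.

Two perturbation results are needed. Hayashi's connecting lemma \cite{H} is used in its usual form. By \cite[Theorem 1]{BDK}, a heterodimensional cycle between two saddles whose indices differ by one, one of them having a non-trivial homoclinic class, is approximated by robust cycles between hyperbolic basic sets containing the continuations of the saddles.

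\subsection{Perturbations in towers}\label{ss.towers}

\begin{lemma}[{\cite[Section 3]{BC}, \cite[Section 2.2]{C2}}]\label{l.tower}
There is $\kappa=\kappa(\dim M)$ such that, if a compact set $X$ contains no periodic point of period at most $\kappa N$, then there is an open set $B$ whose closure is disjoint from its first $N$ iterates, and which each point of $X$ enters in at most $\kappa N$ steps. The components of $B$ can be taken finitely many and arbitrarily small.
\end{lemma}

(To get small components, cover the base of a taller tower by $\dim M+1$ families of small disjoint sets, and shift the families in time.) We take $B$ close to $X\cup\dots\cup f^{\kappa N}(X)$. We fix a compact \emph{core} in $B$ whose interior is entered in at most $\kappa N$ steps by any fine pseudo-orbit starting near $X$.

On each component of $B$ we use affine coordinates $(x,z,y)\in\RR^s\times\RR\times\RR^u$, whose axes are tangent to the splitting at one point, with the maximum norm. We call $(x,y)$ the \emph{base} coordinates. A \emph{vertical map} is a homeomorphism with compact support in $B$ which changes only $z$. We use the same letter for the map and for its $z$-component.

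\begin{lemma}\label{l.realize}
Fix $\cU$ and $\Gamma>1$. Take $N$ large, then $R$ large, then the components of $B$ small, then $\delta$ small. Let $G$ be a smooth vertical map such that
$$|G-z|\le\Gamma\delta,\qquad \Gamma^{-1}\le\partial_zG\le\Gamma,\qquad\|\partial_{x,y}G\|\le\Gamma/R.$$
Then there is $g\in\cU$, equal to $f$ outside $B\cup\dots\cup f^{N-1}(B)$ and $O(\delta)$-close to $f$ in the $C^0$-topology, such that $g^N=f^N\circ G$ on $B$.
\end{lemma}
\begin{proof}
Put $G_j=\mathrm{Id}+\frac jN(G-\mathrm{Id})$, and $g=f^{j+1}\circ G_{j+1}\circ G_j^{-1}\circ f^{-j}$ on $f^j(B)$. The derivative of $G_{j+1}\circ G_j^{-1}$ differs from the identity by $O(\Gamma^2/N)$ in the entry $(z,z)$, by $O(\Gamma^2/R)$ in the rest of that row, and not elsewhere. Since $Df^j$ almost preserves the splitting given by the axes, conjugating by it keeps the first term. The others stay small because $R$ is chosen after $N$.
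\end{proof}

Our maps $G$ will be Lipschitz. They are tacitly mollified, at a scale fixed in advance and much smaller than every margin in the argument. We write $o(1)$ for a quantity which tends to $0$ as the components of $B$, and then $\delta$, become small. The following facts come from the domination. They also hold for diffeomorphisms close enough to $g$, and after rescaling each chart by a constant factor.
\begin{itemize}
\item[(T1)] The center derivative of $g$ along the tower is that of $f$, multiplied by $(1+o(1))\,\partial_zG$.
\item[(T2)] Consider a set of size $O(\delta)$, from the moment $G$ has been applied until its next visit to $B$, a bounded time later. The dynamics is affine and block diagonal up to relative errors $o(1)$. If it multiplies $z$ by $\pm a$, then it multiplies $x$-distances by at most $\lambda^Na$ and $y$-distances by at least $\lambda^{-N}a$.
\item[(T3)] After $G$ has been applied, strong stable leaves have slope $O(\lambda^N\Gamma^2/R)$.
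\end{itemize}

\section{Theorems \ref{t.neutral} and \ref{t.shadow} imply the Main Theorem}\label{s.main}
Let $f$ be generic. We first show that a homoclinic class $\C=H(p)$ with a one-dimensional center is isolated. By (G2) and Baire's argument, it is enough to prove this for some generic diffeomorphisms arbitrarily close to $f$.

\subsection{Classes with two indices}
Assume that $\C$ contains a contracting point $p$ and an expanding point $q$. Every generic diffeomorphism close to $f$ satisfies the assumptions of Theorem~\ref{t.shadow}. Indeed (i) holds since the class equals $H(q)$, and (ii) follows from (G3), (G1) and the inclination lemma. The same is true for its inverse, with $p$ and $q$ exchanged. So a generic $g$ close to $f$ satisfies the conclusion for both $g$ and $g^{-1}$.

If the class of $g$ is not isolated, there are periodic orbits $O_k$, in pairwise distinct other classes, which converge to a subset $\Lambda$ of $H(p)$. Their center exponents tend to $0$. Otherwise Pliss' lemma would give points of infinitely many $O_k$ with invariant manifolds of uniform size, and two of these orbits would be homoclinically related.

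An orbit which meets both $V(q)$ and the shadow of $p$ for $g^{-1}$ belongs to the class. So, up to taking a subsequence and inverting $g$, each $O_k$ avoids $V(q)$, and hence so does $\Lambda$. All measures on $\Lambda$ then have negative center exponent. But a limit of the measures carried by the $O_k$ has exponent $0$, a contradiction.

\subsection{Classes with one index}
Assume now that all periodic orbits of $\C$ are contracting, the other case being symmetric. A hyperbolic class is isolated, so we suppose that $\C$ is not hyperbolic and look for a contradiction. By Baire's argument, there is a neighborhood of $f$ in which the class of $p$ is, generically, not hyperbolic and free of expanding periodic points. The next lemma is a variant of \cite[Section 2.5]{CP}.

\begin{lemma}\label{l.strong}
There are $t>0$ and a neighborhood $\cU'$ of $f$ such that no $g\in\cU'$ has a contracting periodic orbit $O\subset U$, other than that of $p$, with center exponent larger than $-t$ and such that
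$$W^u(O)\pitchfork W^s(p)\neq\emptyset\quad\text{and}\quad W^u(p)\cap W^{ss}(O)\ne\emptyset.$$
\end{lemma}
\begin{proof}
Near each point of such an orbit, take $C^1$ coordinates in which both local strong manifolds lie in $\{z=0\}$, and multiply $z$ by $e^{2t}$ in a tiny neighborhood. This perturbation has size $O(t)$, makes $O$ expanding and keeps both connections. By \cite{BDK}, we get an open set near $f$ where the class of $p$ contains an expanding point. This is excluded.
\end{proof}

\paragraph{\bf Creating a shadow.}
By (G4), choose $O$ homoclinically related to $p$, with a positive center multiplier and a center exponent in $(-t',0)$, where $t'$ is very small with respect to $t$ and $\cU'$. The connecting lemma and Lemma~\ref{l.strong} imply $\C\cap W^{ss}(O)=O$. So the class of $p$ avoids a fixed neighborhood $F$ of a fundamental domain of $W^{ss}_{loc}(O)$, for all diffeomorphisms $C^0$-close to $f$.

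We now make a ``derived from Anosov'' perturbation of size $O(t')$ in a tiny neighborhood of $O$. It replaces $O$ by an expanding orbit $q$ and two contracting orbits $p^-,p^+$. These bound a periodic union $J$ of open center arcs, containing no other periodic orbit than that of $q$. In suitable parameters, each arc is sent to the next one by a map which is $O(t')$-close to the identity in the $C^1$-topology. Since $W^u(p)$ meets $W^s(O)\setminus W^{ss}(O)$, one of the orbits $p^\pm$, say $p^+$, is homoclinically related to $p$.

A generic diffeomorphism close to this one satisfies the assumptions of Theorem~\ref{t.shadow}: the manifold $W^u(q)$ accumulates on $W^u(p^+)$, and (ii) is void by (G3). Let $g$ be generic in the open set that the theorem provides. Its class is not hyperbolic, so it carries an ergodic measure with zero center exponent, and therefore meets $V(q)$. By (G4), the shadow $V(q)$ contains a periodic point $y$ homoclinically related to $p$, with exponent larger than $-t$, outside the orbits of $p$ and $p^\pm$.

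\medskip
\paragraph{\bf Closing the shadow.}
Let $D$ be the union of the strong unstable discs of radius $r$ centered on $J$, where $r$ is small and $|J|\ll r$. We claim:
\begin{equation}\label{e.free}
\text{no point of the class has a local strong stable manifold meeting } D.
\end{equation}
Indeed, a point of the class in $D$ would put $q$ in the class, and any other such point has a backward iterate in $F$.

Let $Z$ be the union of the closed double cones of aperture $1$ whose axes are the arcs of $J$. Each point of $Z$, apart from the orbits of $p^\pm$, is joined to $D$ by a strong stable path of length $O(|J|)$. In particular it is not in the class.

Let $\ell$ be the size of the local strong stable manifolds. Take $a\in D$ such that $g^m(a)$ lies in a strong stable disc of radius $\ell/2$ centered on the orbit of $y$, with $m$ minimal. Then the forward orbit of $a$ avoids $Z$. For $k\ge m$, the point $g^k(a)$ is not in $Z$, by \eqref{e.free}. Minimality gives $g(a)\notin D$, so $a$ and $g(a)$ are at distance comparable to $r$ from $J$. For $2\le k<m$, a visit to $Z$ would give a point of $D$ for which $m-k+1$ iterates suffice.

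Take $C^1$ coordinates in which $D\subset\{x=0\}$ and $J$ lies on the $z$-axis. Choose a vertical vector field pointing toward $p^-$, supported in thinner cones with one apex just beyond $p^+$ and the other just before $p^-$. Its norm is a large multiple of $t'$ times the distance to the boundary of these cones, suitably smoothed. Composing $g$ with its flow gives a path $(g_\tau)_{0\le\tau\le1}$ in $\cU'$, such that under $g_1$ all points of the center arcs, including those slightly beyond $p^+$, converge to $p^-$. The support lies in the union of $Z$ and a tiny neighborhood of the orbit of $p^+$. So it avoids the forward orbit of $a$, a transverse orbit from $y$ to $p$, and the past of a small disc $D_0\subset W^u(p)$ crossing $W^s_{loc}(p^+)$.

For suitable large $n$, the set $g_\tau^n(D_0)$ contains a $u$-dimensional graph arbitrarily close to $\{x=0\}$, depending continuously on $\tau$. It is close to $W^{uu}(p^+)$ when $\tau=0$ and to $W^{uu}(p^-)$ when $\tau=1$. For some $\tau$ it therefore meets $W^{ss}(a)$ very near $a$. Then $W^u(p)$ meets $W^{ss}(y)$ for $g_\tau$, which contradicts Lemma~\ref{l.strong}.

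\subsection{Aperiodic classes}
Suppose that an aperiodic class has a one-dimensional center. Take a filtrating neighborhood $U_0$ of it, from a fixed countable family, in which the splitting persists. The homoclinic classes in $U_0$ are isolated, so the union $\Lambda$ of the aperiodic classes in $U_0$ is compact. By (G3), its measures have zero center exponent.

Given $\cU$, let $V_0$ be given by Theorem~\ref{t.neutral}. Only finitely many classes $H_1,\dots,H_k$ in $U_0$ are not contained in $V_0$. Apply the theorem with $X$ a neighborhood of the union of the other classes, and with $V$ far from the $H_i$.

Let $g'$ be generic and close to the resulting $g$. By (G3) it has no aperiodic class in $X$. Near the $H_i$ it coincides with $f\circ g^{-1}\circ g'$, which is close to $f$, so by (G2) it has just one class near each $H_i$, and this class contains a periodic point. Thus all classes of $g'$ in $U_0$ are homoclinic, hence isolated, hence finitely many. By (G2) their number is locally constant near $g'$.

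Baire's argument now shows that $f$ has finitely many classes in $U_0$. By density of periodic orbits none is aperiodic. This contradiction proves the Main Theorem. \qed

\section{The neutral case: proof of Theorem \ref{t.neutral}}\label{s.neutral}
We drop orbits onto thin horizontal sheets, and expand the center only near graphs which the older sheets avoid. For time-one maps of Anosov flows, related perturbations were studied in \cite{BG}.

\subsection{Sheets and barriers}
Put $\nu=9^u$. Choose $c\colon\ZZ^s\to[0,1)$ and $\gamma_0>0$ such that $c(i)-c(i')$ is at distance at least $\gamma_0$ from $\ZZ$ whenever $0<|i-i'|\le9\nu$. Put $\gamma_l=\gamma_0(100\nu)^{-l}$ and take $\theta\ll\gamma_{2\kappa+1}$.

Let $N,R$ be given by Lemma~\ref{l.realize} for $\Gamma=O(1/\theta)$, with $\lambda^N\ll\theta$; we will enlarge $R$ later. Take $\eta\ll\theta/N$. After a conformal change of metric, the center derivative lies in $[e^{-\eta},e^\eta]$ on a neighborhood $V_0$ of $\Lambda$, which we take free of periodic orbits of period at most $\kappa N$. Apply Lemma~\ref{l.tower} to the maximal invariant set of $X$. In the charts of this metric, we measure $z$ in units of $\delta$, and $x,y$ in units of $R\delta$.

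For each $\alpha=(i,j,k)\in\ZZ^s\times\ZZ^u\times\ZZ$ such that the box of radius $9$ around $(i,k,j)$ lies in $B$, put
$$h_\alpha(y)=k+c(i)+5(|y-j|-1)_+,\qquad\tau_\alpha(x)=k+3-5(|x-i|-1)_+ .$$
The \emph{sheet} of $\alpha$ is the set $\{|x-i|\le3,\ |y-j|\le3,\ |z-h_\alpha(y)|\le5\theta\}$.

\begin{lemma}\label{l.barrier}
For each $\alpha$ there is a function $b_\alpha(x)$, within $1/10$ of $\tau_\alpha$ and with Lipschitz constant bounded in terms of $N$, with the following property. Over $\{|x-i|\le3,|y-j|\le3\}$, its graph stays at vertical distance at least $\gamma_{2\kappa+1}/3$ from the images by $f^t$ of all sheets, for $1\le t\le2\kappa N$.
\end{lemma}
\begin{proof}
The backward orbit of the box of $\alpha$ visits $B$ at most $2\kappa+1$ times in $2\kappa N$ steps, at intervals of at least $N$. We start from $b=\tau_\alpha$ and correct it for each of these visits, beginning with the most recent.

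Work in the chart of the $l$-th visit and put $\gamma=\gamma_l$. By (T2), the box is very thin in $y$, and the current function $b$ has slope $O(\lambda^N)$. So the sheets $\beta=(i,j,k)$ which meet the box have at most $\nu$ values of $j$, and each is horizontal, at some height $z_\beta$, up to $6\theta$. Let $D_\beta=\{|x-i|\le4\}$. Call two sheets adjacent if $|i-i'|\le9$.

Let $\mathcal I$ be the smallest set of sheets which contains those with $z_\beta\le b(i)+2\gamma$, and contains $\beta'$ whenever $\beta'$ is adjacent to some $\beta\in\mathcal I$ with $z_{\beta'}\le z_\beta+2\gamma$. We claim that $z_\beta-b(i)\le3\gamma(\nu+1)$ on $\mathcal I$. Otherwise, consider a shortest chain leading to a larger excess. The excess grows by at most $3\gamma$ at each step. So the last $\nu+1$ sheets have indices $i$ within $9\nu$ of each other and heights within $4\gamma(\nu+2)<\gamma_0$. Two of them have the same $j$, which contradicts the choice of $c$.

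Replace $b$ by
$$\max\Big(b(x),\ \max_{\beta\in\mathcal I}\big[z_\beta+\gamma-10\gamma(\nu+2)\operatorname{dist}(x,D_\beta)\big]\Big).$$
On $D_\beta$, this function is at least $z_\beta+\gamma$ if $\beta\in\mathcal I$, and at most $z_\beta-\gamma$ otherwise. It differs from $b$ by at most $4\gamma(\nu+2)$, and its slope is at most $1$. The later corrections add up to less than $\gamma/2$.
\end{proof}

\subsection{The perturbation}
Define
$$G_0=\min\Big(z,\ \min_\alpha\big[h_\alpha(y)+\theta^{-1}(z-b_\alpha(x))_+\big]\Big),\qquad G=(1-\theta)G_0+\theta z,$$
where the term of $\alpha$ is used only when $|x-i|\le2$ and $|y-j|\le2$. On the boundary of this domain $h_\alpha>b_\alpha$, so the term is at least $z$. Hence $G_0$ is Lipschitz. For $R$ large, Lemma~\ref{l.realize} gives $g\in\cU$.

The function $G_0$ has pieces of three kinds: the identity, \emph{flat} pieces equal to some $h_\alpha$, and \emph{steep} pieces of slope $1/\theta$. Points near a flat piece are sent by $G$ into a sheet. Steep pieces lie within $5\theta$ of the graphs of the $b_\alpha$. Near the core we have $G_0<z$: take $i,j$ nearest to $x,y$, and $k$ with $z-k\in[3/2,5/2)$.

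Consider an orbit in $X$ of a diffeomorphism close to $g$. Suppose that at some visit to $B$ it is near a flat piece. Until it is near a flat piece again, it follows the $f$-images of a sheet, so by Lemma~\ref{l.barrier} it stays away from steep pieces. It is thus near a flat piece at its next visit to the core, if not before. By induction, $\partial_zG\le1$ at all later visits, and $\partial_zG=\theta$ at the visits to the core.

If the orbit is never near a flat piece, then $\partial_zG\ge1$ at all visits, and $\partial_zG\ge1/(2\theta)$ at the visits to the core. Since $\eta N$ is small, (T1) shows that no ergodic measure has zero center exponent. \qed

\section{Widening strips}\label{s.station}
We work in $\RR^s\times\RR\times\RR^u$ and fix a small $\theta>0$. The $z$-axis is cut into \emph{cells} of length $1$. An \emph{entry} $\alpha$ consists of a base point $(x_\alpha,y_\alpha)$, an interval $I_\alpha$ of length $\theta$ in the interior of a cell, and a number $\zeta_\alpha\in[0,1]$. Put $m=3^u$ and $D=20m+200$. The \emph{strip} of $\alpha$ is
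$$\{x_\alpha\}\times I_\alpha\times\{|y-y_\alpha|\le D\}.$$
Entries arrive one after another, in an order which is not known in advance. The base points of two entries in the same cell are at distance at least $1$.

\begin{lemma}\label{l.station}
There are constants $M_0,\gamma$ depending only on the dimension, and a rule which updates a vertical map $A$ at each arrival, with the following properties.
\begin{enumerate}
\item $A$ preserves the cells. It is a composition of $m$ layers, each made of \emph{pushes} with disjoint supports. A push is created by an entry $\alpha$ and is supported in the cell of $\alpha$, at base distance at most $D/4$ from $\alpha$. It has an amplitude $a(x,y)\le\zeta_\alpha$: it moves points by at most $a$, and its $z$-derivative is at least $\max(1-a,\gamma)$. The Lipschitz constants are bounded in terms of $\theta$.
\item Each push has at most $M_0$ \emph{exits}. An exit is an interval $J(y)$, Lipschitz in $y$, attached to an entry $\beta$ with $|x_\beta-x_\alpha|\le1$. From the creation of the push onward, $\{x_\beta\}\times J(y)\times\{y\}$ lies in the image by $A$ of the strip of $\beta$.
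\item If a push has amplitude $a$ at some $(x,y)$, one of its exits $J(y)$ has length at least $a/(2M_0)$. If $a=1$, every point of the cell is within $10^{-3}$ of an exit of length at least $\gamma$.
\item Once $\alpha$ has arrived, for each $y$ within $2$ of $y_\alpha$ there is a push in its cell, created by some $\alpha'$ with $|x_{\alpha'}-x_\alpha|\le1$, whose amplitude at $(x_{\alpha'},y)$ is $\zeta_{\alpha'}$.
\item We have $\partial_zA\le1$, except on a closed set of points $P$ for which $A(P)$ has the same $z$ and $y$ as a point in the image of a strip, at $x$-distance at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cells are treated independently, so we consider the cell $[0,1]$.

\smallskip
\emph{When pushes are created.} Cover $\RR^u$ by the cubes $Q_j=\{|y-j|\le1\}$, $j\in\ZZ^u$. Give them the colors $1,\dots,m$ according to $j$ modulo $3$, so that cubes of the same color are disjoint. Let $\chi_j$ be a cutoff supported in $Q_j$ and equal to $1$ for $|y-j|\le3/4$.

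When $\alpha$ arrives, for $i=1,\dots,m$ in this order, it \emph{marks} the cubes of color $i$ with $|j-y_\alpha|\le3(m-i+1)$. So before marking a cube, it has marked all cubes of lower color which meet it. At most $M_1$ entries mark a given cube and have $x_\alpha$ in a given unit ball, where $M_1$ depends only on the dimension. Put $\rho=1/(2M_1)$.

The entry $\alpha$ creates a push on a cube it marks, in the layer given by the color, if no earlier entry $\beta$ with $|x_\beta-x_\alpha|\le\rho$ has marked that cube. Going back through such earlier entries, we reach one which did create a push after at most $M_1$ steps. This gives (4).

\smallskip
\emph{The cutoff in $x$.} Put $r_m=\rho/10$ and $r_{i-1}=r_i/(100\cdot5^u)$. A push of layer $i$ will be supported in $\{|x-x_\alpha|\le r_i\}\times[0,1]\times Q_j$. Say that two pushes \emph{overlap} if their cubes meet and their $x$-supports meet. If two pushes overlap, the one in the lower layer was created first. Indeed, the creator of the higher one marked the lower cube, and this forbids any later creation there within distance $\rho$.

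Let $\alpha$ create a push of layer $i$ on $Q_j$. Pushes on the same cube have creators more than $\rho$ apart. So at most $5^u$ lower pushes could overlap the new one, and they already exist. We can choose an annulus of width $r_{i-1}$ around $x_\alpha$, with radii in $[r_i/2,r_i]$, which avoids their $x$-supports. Let $\xi(x)$ be a cutoff equal to $1$ inside the annulus and to $0$ outside. The amplitude of the push is $a=\zeta_\alpha\xi(x)\chi_j(y)$. Thus $\xi=1$ on the whole $x$-support of any lower push which it overlaps.

\smallskip
\emph{The displacement.} The push \emph{uses} the strip of $\alpha$, and all strips used by the lower pushes which it overlaps. Their number is at most $M_0=(4m+1)^u$, and they all extend over $Q_j$. Put $\gamma=1/(2000M_0)$. For a used strip $\beta$ and $y\in Q_j$, let $I_\beta(y)$ be its image by the lower layers. These intervals will not change any more. They depend on $y$ in a Lipschitz way and have length at least $\theta'=\theta\gamma^m$.

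Call \emph{gaps} the components of $[0,1]\setminus\bigcup_\beta I_\beta(y)$. On a gap put $v(z,y)=(1-\gamma)(z_0-z)$, where $z_0$ is the midpoint of the gap, or the endpoint $0$ or $1$ if the gap contains it. On each component of $\bigcup_\beta I_\beta(y)$, let $v$ return affinely to $0$ in the two end segments of length $\theta'/3$, and vanish in between. The values of $v$ near a gap tend to $0$ with the length of the gap, so $v$ is Lipschitz in $(z,y)$.

The push is $z\mapsto z+a\,v(z,y)$, and its exits are the images of the $I_\beta(y)$ where $\xi=1$. It multiplies the lengths of the gaps by $1-a(1-\gamma)$, which gives (1) and (3).

We have $v\ge0$ at the top of each $I_\beta(y)$ and $v\le0$ at its bottom. So a push sends each interval it uses onto a larger one. Any higher push which acts on an exit overlaps the push which produced it, and therefore uses the same strip. This gives (2).

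Finally, a push expands only in the end segments, and each of these lies in some $I_\beta(y)$. A point of such a segment is sent into the $z$-range of the exit of $\beta$, whatever the value of $\xi$. The higher layers do not depend on $x$ on the $x$-support of this push. This gives (5).
\end{proof}

\section{The cascade: proof of Theorem \ref{t.shadow}}\label{s.cascade}
Fix a neighborhood $\cU$ of $f$. We first choose constants in the order
$$C_1,\ \sigma,\ Q,\ \beta,\ \beta',\ C_2,\ C_3,\ K,\ \Gamma,\ L,\ N,\ R,$$
each large or small with respect to the previous ones. Here $C_1$ depends only on the dimension, and $N,R$ satisfy Lemma~\ref{l.realize} with $\lambda^NL^{4K+1}\ll1$. We put $\kappa'=2\kappa+3$ and
$$\sigma_j=\sigma(3C_1)^{-j},\qquad\theta=\sigma_{\kappa'}/(100C_1Q).$$

The tower $B$ is chosen in Section~\ref{ss.scales}. There we also define, for each \emph{level} $n=0,\dots,n_*$, a continuous scale $w_n\colon M\to(0,\delta]$, with $w_n/w_{n+1}\in[Q/2,2Q]$. It is constant up to a factor $1+o(1)$ on every ball of radius $O(w_n)$.

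\subsection{The perturbation}
\paragraph{\bf Stations.}
The map $G$ is a composition of $4K$ vertical maps, called \emph{stations}, grouped in $K$ \emph{rounds}. The four stations of a round are labelled by $(\pi,e)\in\{0,1\}^2$. Level $n$ uses the stations with $\pi\equiv n$ modulo $2$.

At the $k$-th station, of round $i$ and label $(\pi,e)$, level $n$ runs Lemma~\ref{l.station} with the following data.
\begin{itemize}
\item[--] The cells have length $w=2^j$, where $j\equiv e$ modulo $2$ and $|\log_2w_n-j|<1$. Their endpoints form the lattice $w(\ZZ+i/2)$.
\item[--] The unit for $x$ is $RL^kw$, and the unit for $y$ is $RL^{4K-k}w$.
\item[--] The number $\zeta_\alpha$ is the value at $\alpha$ of $\zeta=\zeta_i\cdot\zeta_i'(|\log_2w_n-j|)$. We only consider entries with $\zeta_\alpha>0$.
\end{itemize}
Here $\zeta_1\ge\dots\ge\zeta_K$ are cutoffs supported in $B$ and equal to $1$ near the core. The cutoffs $\zeta'_i$ equal $1$ on $[0,0.6]$ and vanish beyond $0.9$. In each of these two families, the closed transition zones are pairwise disjoint.

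So, given a point and a level, at most two rounds are \emph{exceptional}, meaning that a cutoff is in transition. Any other round is either inactive ($\zeta_i=0$) or \emph{active}. In an active round, $\zeta$ equals $0$ or $1$ at the two stations of the level. It equals $1$ at the \emph{main} station, the one for which $|\log_2w_n-j|\le1/2$.

After the map $A$ of Lemma~\ref{l.station}, the station applies a \emph{weak push} for each entry $\alpha$. In the units of $\alpha$, it is supported at base distance at most $4$ and vertical distance at most $30$. It expands only in an interval of length $\theta\gamma^m/3$ in the middle of the image of the strip. Elsewhere, at base distance at most $3$ and vertical distance at most $20$, it has $z$-derivative at most $1-\beta'$. The displacements of the weak pushes are added, and their sum is at most $\beta$. They are negligible in all estimates of positions below.

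\medskip
\paragraph{\bf Choice of the entries.}
The \emph{territory} of an entry is the box of radius $D/2$ around it, in its units. An entry is \emph{blocked} if its box of radius $D$ meets the territory of an entry of a coarser level at the same station. We never add blocked entries, so different levels have disjoint supports at each station. Hence $G$ satisfies the bounds of Lemma~\ref{l.realize} for some $\Gamma$ independent of $L$ and of the number of levels. Let $g$ be the associated diffeomorphism.

A box $\{x_0\}\times I\times Y$ is \emph{filled} at the $k$-th station if the image of $W^u_g(q)\cap B$ by the first $k-1$ stations contains a graph over $I\times Y$ which stays within $L^{-1/2}$ units of $x_0$. An entry is filled if its strip is filled after $I_\alpha$ is replaced by the concentric interval three times as long.

We start from $G=\mathrm{Id}$ and run \emph{phases} $n=0,\dots,n_*$. Phase $n$ adds entries of levels $n$ and $n+1$ (if $n<n_*$), which are not blocked and satisfy the separation required in Section~\ref{s.station}. At any moment, a box is called \emph{certified} if it is filled for the current $G$, and for every $G$ that can be obtained by continuing the phases with arbitrary such entries. Our rule is:
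\begin{quote}
in phase $n$, as long as a certified entry can be added, add one.
\end{quote}
Each phase ends, because of the separation. This defines $G$ and $g$. All the added entries are filled for $g$.

From now on we consider orbits near $\C$ of a diffeomorphism $g'$ very close to $g$.

\begin{lemma}\label{l.derivative}
Outside a compact subset of $V(q)$ we have $\partial_zG\le1$. There we have moreover $\partial_zG\le1-\beta'$ if, at some station, the point is within base distance $3$ and vertical distance $15$ of an entry.
\end{lemma}
\begin{proof}
Suppose that a station expands near $P$, through an entry with cell length $w$. By Lemma~\ref{l.station}(5) and the definition of weak pushes, the image of $P$ is in the $(z,y)$-range of a piece of $W^u(q)$, with a margin of order $\theta\gamma^mw$, at $x$-distance at most $5$ units. At the later stations the $x$-units are at least $L$ times larger, relative to the cells. So they separate $P$ vertically from this piece by $O(\Gamma w/L)$, which is much less than the remaining margin. By (T3), the strong stable leaf of $P$ meets the piece. The second claim follows from the weak push.
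\end{proof}

\subsection{Crossing the tower}
A \emph{witness of level $n$} for a point $P$, at a given station, is a box $\{x_0\}\times I\times Y$ which is certified at the end of phase $n$. Here $Y$ is the ball of radius $2D$ around $y(P)$ in the units of level $n$, and $|x_0-x(P)|\le1/10$. This last distance, and the tolerance in the definition of filled boxes, are measured in units $Q$ times smaller. We write $\ell=|I|\le w_n$ for its length and $d$ for the distance from $z(P)$ to $I$. The exit of the tower counts as station $4K+1$.

\begin{lemma}\label{l.cross}
Let $P\in B$ have a witness $(n,\ell,d)$ with $\ell\ge\sigma_{\kappa'}w_n/Q$. Then $G(P)$ has a witness $(n',\ell',d')$ with $n'\le n$ and $d'\le d+C_2w_{n'}$, such that:
\begin{enumerate}
\item if $n'<n$, then $\ell'\ge w_{n'}/(C_1Q)$;
\item if $n'=n$, then $\ell'\ge\ell/C_1$;
\item if $n'=n$ and $P$ is in the core, then $\ell'\ge w_n/C_1$ and
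$$d'\le\max\big(C_2w_n,\ d+(C_2-K/20)w_n\big).$$
If moreover $d\le Kw_n/100$, the second claim of Lemma~\ref{l.derivative} applies to $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
We cross one station at a time. At the next station the $y$-units are $L$ times smaller and the $x$-units $L$ times larger. So a Lipschitz family of intervals, such as an exit, yields a box for the next station with negligible error. We keep writing $n,\ell,d$ for the current witness.

\smallskip
\emph{Case 0: a territory of level $n''\le n-2$ meets the box of radius $D$ around $P$ or around the witness.} Let $\alpha$ be the corresponding entry. Its strip extends over $y(P)$. The coarser levels do not act on it, level $n''$ is complete after phase $n''$, and the finer levels of this station move points by $O(w_{n''+2})$. The image of the strip thus gives a witness of level $n''+1$, of length at least $\theta\gamma^mw_{n''}/4\ge w_{n''+1}/Q$. The distance increases by $O(w_{n''})$.

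In the other cases only levels $\ge n-1$ act. Levels $\ge n+2$ move points by $O(w_n/Q^2)\ll\theta w_n$, and we neglect them.

\smallskip
\emph{Case 1: the station is used by level $n$.} If $\zeta=0$ nothing happens. Otherwise, the witness contains a certified entry within $10\theta w$ of its end facing $P$, and this entry is not blocked. Since phase $n$ has ended, an entry in the same cell was added at base distance at most $1$. By Lemma~\ref{l.station}(2), the exits of the pushes it provides are certified.

Suppose $\zeta=1$. By items (4) and (3), we get a witness of length at least $\gamma w$, within $10^{-3}w$ of the point of that cell closest to $P$. The point $P$ itself moves by at most $10^{-3}w$, unless a push of amplitude at least $10^{-3}/m$ acts on it. In that event, item (3) gives a witness of length $w/O(1)$ in the cell of $P$, and we take this one.

Suppose $0<\zeta<1$. If $m\zeta w\le\ell/4$, the middle half of the old witness stays certified. Otherwise items (4) and (3) give a witness of length $\ell/O(1)$. The distance increases by at most $3w$.

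\smallskip
\emph{Case 2: the station is used by levels $n\pm1$.} Level $n-1$ is complete. If one of its pushes has amplitude at least $10^{-4}/(mQ)$ at $P$ or on the witness, item (3) gives a witness of level $n-1$ and length $w_{n-1}/O(Q)$. The distance increases by $O(w_{n-1})$. Otherwise, this level moves $P$ and the witness by at most $10^{-3}w_n$, in a known way, and divides $\ell$ by at most $2$.

Level $n+1$ moves points by at most $3w_{n+1}$. This is harmless if $\ell\ge20w_{n+1}$. If $\ell<20w_{n+1}$, we argue as in Case 1 with an entry of level $n+1$, which is allowed in phase $n$. We get a witness of length $\ell/O(1)$, and $d$ increases by $O(w_{n+1})$. The only obstruction is that this entry may be blocked by an entry of level $n-1$. Then the argument of Case 0 gives a witness of level $n$ and length at least $\theta\gamma^mw_{n-1}/4$, and $d$ increases by $O(w_{n-1})$. That length is a multiple of $w_n$ independent of $Q$, hence much larger than $C_1w_{n+1}$.

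\smallskip
\emph{Lengths.} Above, $O(1)$ depends only on the dimension. Each station divides $\ell$ by at most $O(1)$, inactive rounds do nothing, and each main station of an active round restores $\ell\ge w_n/O(1)$. There are at most two exceptional rounds. This gives the bounds on $\ell'$, with $C_1$ depending only on the dimension. It also shows that $\ell\ge100\,\theta w_n$ throughout, as we needed, and that the obstruction of Case 2 occurs at most once per level.

\smallskip
\emph{Distances.} Consider two consecutive active rounds, without change of level and without that obstruction. Each station either produces a witness at distance at most $2w_n$, or moves $P$ and lets the facing end of the witness recede by at most $w_n/100$ in total. The first main station brings this end to the lattice of its round. The second one brings it to the next point of a lattice shifted by half a cell. So the two rounds decrease $d$ by at least $w_n/5$, or leave $d\le5w_n$.

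The other rounds increase $d$ by a bounded multiple of the current scale, a bounded number of times per level. Summing over the levels gives the bounds on $d'$. Finally, in the core and with $d\le Kw_n/100$, we have $d\le6w_n$ at some main station. The entry found in Case 1 is then close enough to $P$ for Lemma~\ref{l.derivative}.
\end{proof}

\subsection{Choice of the tower and of the scales}\label{ss.scales}
Let $\Pi$ be the union of the orbit of $p$ and of the contracting periodic orbits of $\C$ of period at most $\kappa N$. Choose $c<10^{-3}/(\kappa N)$ such that their center exponents are less than $-3c$. Then choose $\eta>0$ very small with respect to all the previous constants.

Given a compact set $\Delta\subset W^u(q)$, call \emph{hit} a point whose local strong stable manifold meets $\Delta$. By (ii), the measures on $\C\setminus V(q)$ have non-positive exponents. So, for $\Delta$ and $N_0$ large, the orbit segments of length $N_0$ near $\C$ without hits have average center expansion less than $\eta$.

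Averaging over $N_0$ iterates, we get a conformal change of metric in which the logarithm of the center derivative is a function $\varphi$, continuously extended to $M$, such that:
\begin{itemize}
\item[--] $\varphi\le\eta$ along any orbit near $\C$ which had no hit in the last $N_0$ steps;
\item[--] $\varphi\le-2c$ on a neighborhood $\Omega_0$ of $\Pi$.
\end{itemize}
We use this metric from now on. We enlarge $\Delta$ so that all points near the expanding orbits of $\C$ of period at most $\kappa N$ are hits. By (i), we can also require that each point near $\C$ is very close to the center of a strong unstable disc of fixed size in the interior of $\Delta$. Here ``very close'' means that the center derivative varies by much less than $c$ at that distance.

All this persists under $C^0$-small perturbations in $\cU$. We replace $f$ by a $C^1$-close smooth diffeomorphism which is affine near $\Pi$.

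The next lemma provides witnesses which do not depend on $G$. Call \emph{seed} for $P_t$ a box near $P_t$ which is filled for every $G$ allowed above, has vertical length a large fixed multiple of $\delta$, and satisfies the conditions on $x_0$ and $Y$ for a witness of level $0$. Outside $B$ we use any frame adapted to the splitting, and we require the box to be long enough to survive the end of a passage through the tower.

\begin{lemma}\label{l.seed}
There is $r_1$, independent of the tower and of $\delta$, and for each small $\delta$ an integer $T$, which can be taken arbitrarily large, such that for any orbit $(P_t)$ of $g'$ near $\C$:
\begin{enumerate}
\item if $P_0$ is a hit, there is a seed with $d=0$ at some time in $[N_0,T]$;
\item if $\varphi\le\eta$ on $P_0,\dots,P_T$, with average at most $-c/8$, there is a seed with $d\le r_1\delta$ at some time $t_1$. Moreover $T-t_1$ is at least a fixed fraction of $T$, and the averages of $\varphi$ over $[t_1,t]$ are at most $-c/2000$ for $t\le T$, up to a bounded error in the sums.
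\end{enumerate}
\end{lemma}
\begin{proof}
All the diffeomorphisms involved are $O(\delta)$-close to $f$ and preserve thin cones around $E^c\oplus E^u$. So if, for each of them, $W^u(q)$ contains a center-unstable disc of center radius $\rho$ near a given point, then near the image it contains one of radius about $a\rho-O(\delta)$, where $a$ is the center derivative of $f$.

(1) Follow the point of $\Delta$ in the strong stable leaf of $P_0$, with discs of radii $\rho_{t+1}=\lambda^{1/2}\min(1,a)\rho_t$, measured in the adapted metric. The loss $O(\delta)$ is absorbed as long as $\rho_t$ is a large multiple of $\delta$. The strong stable distance to $P_t$ decreases faster than $\rho_t$. We stop when $\rho_t$ reaches that multiple of $\delta$.

(2) Let $S(t)$ be the logarithm of the center derivative of $f$ along $P_0,\dots,P_t$, interpolated affinely, and let $F(t)=S(t)+ct/1000$. Call $t$ \emph{regular} if $F$ takes the value $F(t)\in[F(T),0]$ only once. Such a time is a Pliss time both forward and backward. The values taken more than once have measure at most the positive variation of $F$, which is at most $(2\eta+c/1000)T$. Between regular times $S$ drops more than $F$. So the values of $S$ at regular times fill at least $9/10$ of $[S(T),0]$. Given $H$, for $T$ large there are therefore regular times $t_0<t_1$ with $S(t_0)-S(t_1)=H$ and $S(t_1)\ge S(T)/2$. We round them to integers.

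A strong unstable disc of $\Delta$ passes very close to $P_{t_0}$. It contains a point whose $f$-orbit follows $(P_t)$ until time $t_1$. Since $t_0$ is regular, their distance decreases exponentially, and since $f$ is smooth the distortion is bounded independently of $\delta$. So at time $t_1$ we have a strip of $W^u(q)$ whose width is comparable to $e^{-H}$, at distance $O(e^{-H})$ from $P_{t_1}$. Since $t_1$ is regular, the errors $O(\delta)$, divided by the successive widths, add up to $O(\delta e^H)$. We choose $e^{-H}$ to be a large multiple of $\delta$.
\end{proof}

Part (2) is the place where the uniform expansion of $E^u$ is essential.

Choose $T_1$ large with respect to $r_1$. Choose a small neighborhood $\Omega$ of $\Pi$, inside the region where $f$ is affine, such that any orbit leaving $\Omega$ then spends $T_1+3\kappa N$ steps in $\Omega_0\setminus\Omega$. Apply Lemma~\ref{l.tower} to $\C$ with $\Omega$ and small neighborhoods of the short expanding orbits removed. Then fix $\delta$ and $T$.

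Away from hits, a \emph{block} is the part of an orbit between two consecutive visits to the core. It consists of a possible \emph{sojourn} in $\Omega$ and at most $\kappa N+1$ other steps, and it contains at most $\kappa'$ visits to $B$. Since $f$ is affine in $\Omega$, (T2) remains true across sojourns.

Take $T'\gg T/c$. Let $\omega\colon M\to[1/T',1]$ be continuous, equal to $1/T'$ on $\Omega$ and to $1$ outside $\Omega_0$. By the contraction principle there is a continuous function $b$ with
$$b\circ f=\operatorname{median}\big(-cT',\ (1-\omega/T')\,b+\varphi,\ 0\big).$$
We set $w_n=\delta Q^{-n}e^{t_nb}$. We take $t_n=0$ for a number of levels much larger than $T$, and until $w_n$ is tiny with respect to the modulus of continuity of $b$. Then $t_n$ increases slowly to $1$. Finally $t_n=1$ for a number of levels much larger than $T$, and this fixes $n_*$.

In the scale $w_n$, the logarithm of the center derivative is $\psi_n=\varphi+t_n(b-b\circ f)$. Checking the three cases of the median gives
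\begin{equation}\label{e.psi}
\min(\varphi,0)-c\omega\le\psi_n\le\max(\varphi,0),
\end{equation}
and
\begin{equation}\label{e.floor}
\psi_n\ge-c\omega\quad\text{if } t_n=1 \text{ and } b\circ f>-cT'.
\end{equation}
We also note:
\begin{equation}\label{e.clip}
\text{if } b(P)=-cT',\text{ then }\sum_{i=1}^j\varphi(f^{-i}P)\le-cj/4\ \text{ for } j\le T,
\end{equation}
provided $\varphi\le\eta$ on these points. Indeed $b\le-cT'/2$ on them, so $\varphi\le b\circ f-b-c\omega/2$, and the sum is at most $-\frac c2\sum\omega$. We conclude because $\varphi\le-2c$ wherever $\omega<1$.

\subsection{Following an orbit}
Consider an orbit with a witness, during a period when $\varphi\le\eta$ and all sojourns last at most $T$. We propagate the witness as follows.

In the tower we use Lemma~\ref{l.cross}, and shorten the new witness to the exact length stated there. Between two visits to $B$ we take its image by $f$. At the $j$-th visit of a block, we pass to the first level $n'\ge n$ for which $\ell\ge\sigma_jw_{n'}/Q$. By (T2) and the choice of $N$, this gives a witness of level $n'$. If $n'>n$ we call this a \emph{drop}. The witness is \emph{lost} if no level $n'\le n_*$ works.

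Let $a$ denote the center derivative in the scale $w_n$. By \eqref{e.psi} it is at most $2$ over any part of a block. By the choice of the $\sigma_j$, a drop requires $a<1/2$ between the two visits. Also $c\sum\omega$ is small on a block. Writing $\varphi^-=\max(-\varphi,0)$, we deduce from \eqref{e.psi} and \eqref{e.floor}:
\begin{itemize}
\item[(D1)] the number of levels dropped is $O(\sum\varphi^-)$;
\item[(D2)] at the levels with $t_n=1$, a drop occurs only if $b$ reaches $-cT'$.
\end{itemize}

Let $r$ and $r'$ be the ratios $d/\ell$ after two consecutive crossings of the core. A crossing outside the core replaces a ratio $r$ by at most $2C_1r+O(1)$, where $O(1)$ does not depend on $K$. There are three kinds of blocks.
\begin{itemize}
\item[(A)] \emph{The level changed in the initial crossing, or later but before the final crossing.} The witness then reaches the core with $\ell\le4\sigma w_n$, and leaves it with length at least $w_n/(2C_1)$. For $\sigma$ small this gives $r'\le r/100+C_3$.
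\item[(B)] \emph{The level changes only in the final crossing.} Then $r'\le2ar+C_3$, and the next block is of kind (A).
\item[(C)] \emph{The level does not change.} Then Lemma~\ref{l.cross}(3) gives $r'\le\max(C_3,\ ar-K/20)$.
\end{itemize}

Put $r_*=100C_3$. Call a witness \emph{good} if $r\le r_*$, or if $r\le5r_*$ just after a crossing which changed the level. As $K\gg r_*$, a good witness stays good. Moreover, in a block of kind (C) a good witness reaches the core with $d\le Kw_n/100$, so the second claim of Lemma~\ref{l.derivative} applies.

A seed yields a witness at the next visit to $B$. Those of Lemma~\ref{l.seed}(1) are good after the next crossing of the core. For the others we use the following lemma. Say that a crossing of the core is \emph{settled} if it is neither in a sojourn nor in the $T_1$ steps which follow one.

\begin{lemma}\label{l.recover}
Suppose that, during the $T$ steps before a settled crossing, $\varphi\le\eta$ and the average of $\varphi$ is at most $-c/8$. Then there is a good witness of level $O(T)$ after this crossing.
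\end{lemma}
\begin{proof}
Propagate the seed of Lemma~\ref{l.seed}(2), whose ratio is $O(r_1)$. By (D1) its level remains $O(T)$, where $t_n=0$. As long as it is not good, a block of kind (A) divides the ratio by $50$. A block of kind (B) multiplies it by at most $5$ and is followed by one of kind (A). A block of kind (C) multiplies it by at most $a$.

So along blocks without sojourn, $\log r$ decreases by at least $\epsilon\sum\varphi^--2\eta\cdot(\text{time})-O(1)$, where $\epsilon>0$ depends only on $N$ and $f$. Since $\eta\ll\epsilon c$, the ratio decreases exponentially from time $t_1$ on. Hence the witness becomes good, unless a sojourn comes first. In that case the ratio is still $O(r_1)$ after the sojourn. The next $T_1$ steps, where $\varphi\le-2c$, then make the witness good.
\end{proof}

\subsection{Conclusion of the proof}
Let $\mu$ be an ergodic measure of $g'$ on $H(p)$ whose support is disjoint from $V(q)$. Take a homoclinic orbit of $p$ which follows a $\mu$-typical orbit very closely during a long time interval, of length $\mathcal L$. During this interval it has no hit, and it avoids the compact set of Lemma~\ref{l.derivative}.

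\smallskip
\emph{The orbit has good witnesses.} If the orbit had a hit before the interval, apply Lemma~\ref{l.seed}(1) to the last one. Otherwise its past is an infinite sojourn near $p$, and we apply Lemma~\ref{l.recover}. We then propagate the witness. This can fail in two ways.

First, a sojourn may last more than $T$. Then Lemma~\ref{l.recover} applies at the next settled crossing.

Second, the witness may be lost. By (D1), it has then spent the last $T$ steps at levels with $t_n=1$, where the orbit is moved by negligible amounts and follows an orbit of $f$. By (D2), the function $b$ has just reached $-cT'$. Until the next settled crossing, the orbit is in $\Omega_0$ except for at most $2\kappa N$ steps. By \eqref{e.clip}, Lemma~\ref{l.recover} applies at that crossing too.

\smallskip
\emph{The exponent is negative.} Let $\Phi$ be the sum of $\varphi^-$ over the interval. Below, $O(1)$ does not depend on $\mathcal L$. By (T1), the logarithm of the center derivative of $g'$ over the interval is at most
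$$2\eta\mathcal L-\Phi+\sum\log\partial_zG+O(1),$$
where the sum is over the visits to $B$. Each of its terms is non-positive. If $\Phi\ge3\eta\mathcal L$, the total is at most $-\eta\mathcal L+O(1)$.

Suppose that $\Phi<3\eta\mathcal L$. The time spent in $\Omega_0$ is at most $\Phi/(2c)$. The total increase of the level is at most $C\Phi+O(1)$, with $C$ independent of $\eta$. This follows from (D1), since each restart after a long sojourn costs $O(T)$ levels and contributes at least $2cT$ to $\Phi$. The total decrease of the level satisfies the same bound. Hence so does the number of blocks which are not of kind (C) or which lack a good witness.

Since $\eta$ is small, at least $\mathcal L/(2\kappa N)-O(1)$ blocks are of kind (C) with a good witness. Each of them contributes at most $\log(1-\beta')$. The total is again at most $-\eta\mathcal L+O(1)$.

Thus the center exponent of $\mu$ is at most $-\eta$. The argument involves only finitely many certified boxes and bounded stretches of time, so it applies to all $g'$ in a neighborhood of $g$. This proves Theorem~\ref{t.shadow}. \qed

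\section{Consequences}\label{s.cons}

\begin{proof}[Proof of Corollary~\ref{c.tang}]
By \cite[Theorem 1.1]{CSY}, the aperiodic classes of a generic $f\in\diff^1(M)\setminus\HT$ have a one-dimensional center. The Main Theorem therefore excludes them. By the same theorem of \cite{CSY}, each homoclinic class is hyperbolic, or has a one-dimensional center, or has at least two non-uniform one-dimensional central bundles. Classes of the first two kinds are isolated. By \cite[Section 1.4]{CSY}, there are only finitely many of the third kind.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ph}]
For generic $f\in\mathcal P$ all classes are isolated homoclinic classes, so by compactness there are finitely many. By (G2), their number is the same for all diffeomorphisms close to $f$.
\end{proof}

\end{document}
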